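\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{A\!}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\bias}{\operatorname{bias}}
\newcommand{\T}{^{\top}}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\title{A Residual Bootstrap for Overparameterized Regression\\ and Its Exact Dimension Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

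\begin{abstract}
We determine how large the dimension of a linear model can be before the residual bootstrap becomes impossible, when neither sparsity nor low-rank structure is available. The rows of the $n\times p$ design are i.i.d.\ from an unknown and otherwise arbitrary distribution whose second moment matrix has bounded operator norm and trace at most $r_n$. The coefficient vector has bounded Euclidean norm, and the errors have finite variance. We prove that the error distribution can be estimated consistently over this class if and only if $r_n\le n(\log n)^{o(1)}$. Below the threshold, resampling from our estimate approximates the centered laws of all ridge contrasts simultaneously in the Mallows metric. This covers every fixed ratio $p/n$, including cases where least squares interpolates the data and the regression function cannot be estimated consistently. Above the threshold, no method can approximate the centered law of even one fitted value, for any choice of the ridge parameter. The same construction gives asymptotically valid confidence intervals for a mean response around an arbitrary predictor, with its bias included. The estimator is a signed combination of gradient descent fits arranged in a tree.
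\end{abstract}

\section{Introduction}\label{sec:intro}

The residual bootstrap (RB) is usually justified in two steps. One first shows that the regression function is estimated well, and then concludes that the residuals can stand in for the errors. For least squares this works when $p/n\to0$, and it breaks down when $p/n\asymp1$~\cite{freedman,bf83}. Later work restored the first step by assuming structure, either sparsity in the coefficients~\cite{chatterjee,zhangpolitis} or, in the paper of Lopes~\cite{lopes}, decay in the singular values of the design. This leaves open how much structure the bootstrap itself requires. The question is sharpest when $p>n$, because the least-squares residuals then typically vanish, and there is nothing left to rescale or deconvolve.

\paragraph{The model.} We observe $n$ i.i.d.\ pairs $(X_i,Y_i)\in\R^p\times\R$. In matrix form,
\begin{equation}\label{model}
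Y=X\beta+\ve,
\end{equation}
where $X$ has rows $X_i\T$, and the errors are independent of $X$ with an unknown law $F_0$ of mean $0$ and variance $\sigma^2$. The law $F_0$ is fixed, while $p$, $\beta$ and the law of $X_1$ may change with $n$. Put $\Sigma=\E[X_1X_1\T]$. As in~\cite{lopes}, we take $\|\beta\|_2$ and $\|\Sigma\|_{\rm op}$ to be bounded, and we study contrasts $c\T(\hat\beta_\rho-\beta)$ of the ridge estimator $\hat\beta_\rho$.

We measure the size of the model by $\tr(\Sigma)$, which is $O(p)$ in all cases and is much smaller when the design is nearly low rank. The random design theorem in~\cite{lopes} assumes Gaussian rows, $p<n$, and power-law decay of the eigenvalues of $\Sigma$, so that $\tr(\Sigma)=o(n)$. Once $\tr(\Sigma)\asymp n$, the minimax prediction risk no longer tends to zero, even for isotropic Gaussian rows~\cite{dicker16}.

\paragraph{Intuition for the threshold.} Suppose first that $\Sigma=I$ and $p=Sn$, with $S$ large. For a held-out row $x$, the number $x\T X\T Y/n$ is unbiased for $x\T\beta$, and its variance is typically of order $S$. If the data are cut into $k$ batches, we get $k$ independent estimates with standard deviation about $\sqrt{Sk}$. Averaging them gains a factor $k^{-1/2}$ and returns us to where we began. However, there is a rule that turns the $k$ estimates into a \emph{signed} measure whose expectation is a probability distribution, and this distribution is concentrated around $x\T\beta$ with the better factor $k^{-2/3}$. The signed measure has total variation $e^{O(k)}$, so it is useless for a single $x$. But the bootstrap only needs an average over held-out points, and this average is stable as long as $k\ll\log n$.

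When $\Sigma$ is unknown, it takes $L$ steps of gradient descent to approximate $x\T\beta$, and the rule must be applied once for each step. The number of batches then becomes a power of $S$ that grows with $L$. Consistency requires $L\to\infty$, so every fixed power of $S$ must stay below $\log n$. Our lower bound shows that this restriction applies to all methods.

\paragraph{Contributions and outline.} The main result, Theorem~\ref{thm:main}, states that a consistent RB exists for the class of designs with $\tr(\Sigma)\le r_n$ if and only if
\begin{equation}\label{threshold}
r_n\le n(\log n)^{o(1)}.
\end{equation}
The positive half needs no eigenvalue decay, no independence among the coordinates of $X_1$, and no moments beyond the second. It follows from Theorem~\ref{thm:upper}, which estimates the law of $g(X_1,Y_1)-X_1\T\beta$ for any square-integrable function $g$ and allows heteroscedasticity or misspecification. The negative half follows from Theorem~\ref{thm:lower}, and it holds even for well-conditioned designs with bounded moments of every order.

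For $p<n$, Mammen~\cite{mammen} described the bias of the empirical distribution of the residuals. El Karoui and Purdom~\cite{ekp} proposed to deconvolve leave-one-out prediction errors, with a correction that depends on the design distribution. For $p>n$ without sparsity, the closest results we know concern scalar parameters. Dicker~\cite{dicker14} and Verzelen and Gassiat~\cite{vg} studied the estimation of $\sigma^2$ for Gaussian designs. Kong and Valiant~\cite{kv} showed that $\sigma^2$ can be estimated with unknown $\Sigma$ up to $p=n^{1+o(1)}$, when $X_1$ is a linear image of a vector with i.i.d.\ entries. Linear functionals of $\beta$ are treated in~\cite{clm,lu}, and the law of i.i.d.\ random coefficients in~\cite{fsww}. Here the target is the whole error law and the design distribution is unrestricted, and the resulting threshold differs from the one in~\cite{kv}.

Several ingredients are borrowed. Unbiased estimation of an approximating polynomial is a standard method for functionals~\cite{lns}, and Tian, Kong and Valiant~\cite{tkv} showed that a population of coin biases can be learned to accuracy $1/k$ from $k$ tosses of each coin. Polynomials in $\Sigma$ are used in place of $\Sigma^{-1}$ in~\cite{kv}. Our combination rule imitates quantum amplitude estimation and its use for estimating means~\cite{bhmt,montanaro}, viewed through the polynomial method~\cite{beals}. Nested quantum algorithms of this kind appear in~\cite{bhsw,swb}, although our procedure and proofs are entirely classical. The lower bound uses high-frequency perturbations, as in deconvolution~\cite{carrollhall}, and second moment bounds on posterior overlaps, as in spiked matrix models~\cite{banks}.

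Section~\ref{sec:method} describes the procedure, Section~\ref{sec:main} states the results, and Section~\ref{sec:limits} discusses their scope. The proofs are in the appendices.

\paragraph{Notation and conventions.} The pair $(x,y)$ denotes a fresh observation with law $P$, and $\ve_0=y-x\T\beta$. The law of $U$ is $\cL(U)$, and we identify a law on $\R$ with its distribution function. For a signed measure $\Lambda$, we write $\|\Lambda\|$ for its total variation norm and $\Lambda h=\int h\,d\Lambda$. The relation $a_n\lesssim b_n$ means $a_n=O(b_n)$. Condition~\eqref{threshold} means that for each $\delta>0$, we have $r_n\le n(\log n)^\delta$ for all large $n$.

\section{Problem setup and methodology}\label{sec:method}

\paragraph{Problem setup.} For $\rho\ge0$, let $\hat\beta_\rho=(X\T X+\rho I)^{+}X\T Y$, where $+$ denotes the pseudoinverse. For $c\in\R^p$, put
\[
a_\rho(c)=X(X\T X+\rho I)^{+}c,\qquad v_\rho(c)=\sigma^2\|a_\rho(c)\|_2^2 .
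\]
Following~\cite{lopes}, let $\Phi_\rho(F;c)$ be the law of $a_\rho(c)\T\ve^*$ when $X$ is held fixed and $\ve^*$ has i.i.d.\ entries from $F$. Given $X$, the law $\Psi_\rho(F_0;c)$ of $c\T(\hat\beta_\rho-\beta)$ is the translate of $\Phi_\rho(F_0;c)$ by $\bias_\rho(c)=c\T(\E[\hat\beta_\rho|X]-\beta)$. An RB method replaces $F_0$ with a centered estimate $\hat F$. To construct $\hat F$, we estimate the more general object
\[
H_g=\cL\big(g(x,y)-x\T\beta\big)
\]
for a given function $g$. The choice $g(x,y)=y$ gives $H_g=F_0$.

\paragraph{A signed combination rule.} For an integer $k\ge1$, let $\phi$ be a random angle in $[-\pi,\pi]$ with the Fej\'er--Korovkin density, which is proportional to
\begin{equation}\label{korovkin}
\Big|\sum_{j=0}^k\sin\Big(\frac{(j+1)\pi}{k+2}\Big)e^{\mathrm{i}j\phi}\Big|^2 .
\end{equation}
For $q=(1-\cos\theta)/2$ with $\theta\in[0,\pi]$, let $J_k(q)$ be the law of $(1-\cos(\theta+\phi))/2$. Appendix~\ref{app:rule} shows that this law is a polynomial in $q$. That is, $J_k(q)=\sum_{j=0}^kq^jJ_{k,j}$ for fixed signed measures $J_{k,j}$ on $[0,1]$. For real numbers $q_1,\dots,q_k$, define
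\[
J_k(q_1,\dots,q_k)=\sum_{j=0}^k q_1\cdots q_j\,J_{k,j}.
\]
Next, for $B\ge1$, encode the positive and negative parts of $w\in\R$ by the smooth functions
\[
q^{\pm}(w)=1-\exp(-w^{\pm}/B),\qquad w^{\pm}=\tfrac12\big(\sqrt{1+w^2}\pm w\big).
\]
Given signed measures $\Lambda_1,\dots,\Lambda_{2k}$ on $\R$, let $\mathcal C_{k,B}(\Lambda_1,\dots,\Lambda_{2k})$ be the image of the product measure
\begin{equation}\label{rule}
J_k(\Lambda_1q^+,\dots,\Lambda_kq^+)\otimes J_k(\Lambda_{k+1}q^-,\dots,\Lambda_{2k}q^-)
\end{equation}
under the map $(s,t)\mapsto B(s-t)$.

\paragraph{Gradient steps and tuning parameters.} A \emph{step} with a batch $\mathcal I\subset\{1,\dots,n\}$ and a set $A\subset\R^p\times\R$ is the affine map
\[
b\ \mapsto\ b+\frac1{|\mathcal I|}\sum_{i\in \mathcal I}X_i(Y_i-X_i\T b)\,1_A(X_i,Y_i).
\]
The only free parameter is the number of steps $L$. Put $\delta_L=20^{-L}/8$, $S=\lceil(\log n)^{2\delta_L}\rceil$ and $D=nS$. For $\ell=1,\dots,L$, put
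\[
k_\ell=S^{20^{L+1-\ell}},\quad B_\ell=k_\ell^{5/4},\quad N_\ell=\prod_{j=\ell}^L2k_j,\quad m_\ell=\Big\lfloor\frac{n}{3LN_\ell}\Big\rfloor,\quad \tau_\ell=n^{\ell/(20L)} .
\]

\paragraph{Resampling algorithm.} All batches below are disjoint and chosen in advance. Stages 1 and 2 each use at most $n/3$ observations.
\begin{enumerate}
\item \emph{Pilot stage.} Put $\tilde b_0=0$. For $\ell=1,\dots,L$, define
\[
A_\ell=\big\{(x,y):\ \|x\|_2^2\le D,\ \ |y|\le\tau_1,\ \ |x\T\tilde b_{\ell-1}|\le\tau_\ell\big\}.
\]
If $\ell<L$, obtain $\tilde b_\ell$ by restarting from $0$ and taking $\ell$ steps with the sets $A_1,\dots,A_\ell$, each on a new batch of size $m_1$.

\item \emph{A tree of fits.} Form a tree with its leaves at level $1$ and its root at level $L+1$, in which every node at level $\ell+1$ has $2k_\ell$ children. Give each of the $N_\ell$ nodes at level $\ell\le L$ a new batch of size $m_\ell$. For each leaf $\omega$, start from $\hat b_{\omega,0}=0$ and compute iterates $\hat b_{\omega,1},\dots,\hat b_{\omega,L}$. The $\ell$th step uses $A_\ell$ and the batch at level $\ell$ on the path from $\omega$ to the root. Put $\hat b_\omega=\frac1L\sum_{\ell=1}^L\hat b_{\omega,\ell}$.

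\item \emph{Signed combination.} For $x\in\R^p$, assign to each leaf $\omega$ the unit mass at $x\T\hat b_\omega$. Assign to each node at level $\ell+1$ the result of applying $\mathcal C_{k_\ell,B_\ell}$ to the measures of its children. Call the measure at the root $\Lambda^x$.

\item \emph{Averaging.} Let $\mathcal I_0$ index the unused observations, and put
\[
\tilde H(t)=\frac1{|\mathcal I_0|}\sum_{i\in \mathcal I_0}\Lambda^{X_i}\big([\,g(X_i,Y_i)-t,\ \infty)\big).
\]
Let $\hat H_g$ minimize $\int|G-\tilde H|\,dt$ over distribution functions $G$, up to an error of $1/n$. (For measurability, take the first such $G$ in a fixed countable dense family.)

\item \emph{Resampling.} Take $g(x,y)=y$. Let $\hat F$ be the law obtained by clipping a draw from $\hat H_g$ to $[-L^{1/4},L^{1/4}]$ and then subtracting the mean. Draw $\ve^*$ with i.i.d.\ entries from $\hat F$, and return $a_\rho(c)\T\ve^*$.
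\end{enumerate}

\section{Main results}\label{sec:main}

\paragraph{Metrics and model classes.} For $s\in\{1,2\}$, the Mallows metric $d_s(F,G)$ is the infimum of $(\E|U-V|^s)^{1/s}$ over couplings of $U\sim F$ and $V\sim G$. Recall that $d_1(F,G)=\int|F-G|\,dt$; see~\cite{bf81}. We use the following conditions.

\begin{assumption}\label{A1}
$\|\beta\|_2\le1$, $\|\Sigma\|_{\rm op}\le1$, and $\tr(\Sigma)\le r$.
\end{assumption}
\begin{assumption}\label{A2}
The error $\ve_0$ is independent of $x$, and its law $F_0$ has mean $0$ and variance $\sigma^2\in(0,1]$.
\end{assumption}
\begin{assumption}\label{A3}
Either (a) $\E[\ve_0|x]=0$ and $\E[\ve_0^2|x]\le1$, or (b) $\E[x\ve_0]=0$ and $\E[\ve_0^4]\le1$.
\end{assumption}

Let $\cP(r;F_0)$ be the class of models, in any dimension $p$, that satisfy A\ref{A1} and A\ref{A2}. Let $\cP'(r)$ be the larger class that satisfies A\ref{A1} and A\ref{A3}. Under A\ref{A3}(b), the linear model need not be correct, and $x\T\beta$ is just the best linear predictor of $y$.

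\subsection{Estimating the error law without estimating the regression function}

The first lemma records what the combination rule achieves.

\begin{lemma}\label{lem:rule}
Let $\Lambda_1,\dots,\Lambda_{2k}$ be i.i.d.\ random signed measures with $\|\Lambda_j\|\le M$ for a constant $M\ge1$. Then $\Lambda=\mathcal C_{k,B}(\Lambda_1,\dots,\Lambda_{2k})$ is supported on $[-B,B]$, has total mass $1$, and satisfies $\|\Lambda\|\le(13M)^{2k}$. If $\mu=\E\Lambda_1$ is a probability measure, then so is $\mu'=\E\Lambda$. In that case, for any square-integrable random variable $W$, and with $e=d_1(\mu,\cL(W))$,
\begin{equation}\label{rulebound}
\int|w-\E W|\,\mu'(dw)\ \le\ e+\frac{1+\E W^2}{2B}+2\pi\Big(\frac{\sqrt{B(1+\E|W|+e)}}{k}+\frac B{k^2}\Big).
\end{equation}
\end{lemma}

\paragraph{Remarks.} If $e=0$ and $\E W^2=s^2\ge1$, then the choice $B=sk^{2/3}$ makes the right side $O(sk^{-2/3})$. It is equally important that $\mu'$ is nonnegative however heavy the tails of $\mu$ are. Because of this, the factor $(13M)^{2k}$ never multiplies a bias, and the rule can be nested.

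\begin{theorem}[estimation]\label{thm:upper}
For every integer $L\ge1$,
\[
\limsup_{n\to\infty}\ \sup_{P,\,g}\ \E\,d_1(\hat H_g,H_g)\ \le\ \frac4{\sqrt L},
\]
where the supremum is over $P\in\cP'\big(n(\log n)^{\delta_L}\big)$ and functions $g$ with $\E\,g(x,y)^2\le\log n$. Consequently, if $r_n$ satisfies~\eqref{threshold}, then there is a sequence $L_n\to\infty$, depending only on $(r_n)$, for which the corresponding supremum over $\cP'(r_n)$ is at most $5/\sqrt{L_n}$ for all large $n$.
\end{theorem}

\paragraph{Remarks.} Take $g(x,y)=y$ and assume A\ref{A3}(b). Then $\int\min\{w^2,\sqrt{L_n}\}\,d\hat H_g(w)$ estimates the unexplained variance $\min_b\E(y-x\T b)^2$ with mean absolute error at most $10L_n^{-1/4}+L_n^{-1/2}$. So this quantity can be estimated from $n=o(p)$ observations when the model is misspecified and $\Sigma$ is unknown. Kong and Valiant~\cite{kv} handled each of these two difficulties separately, with a much larger saving in sample size, and left their combination unresolved.

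\subsection{A matching impossibility result}

\begin{theorem}[indistinguishable error laws]\label{thm:lower}
For every $\delta>0$, there are two distinct symmetric laws $F_+$ and $F_-$, not depending on $n$, whose moments of all orders are finite and agree, and which have the following property. For all large $n$, there are mixtures $\Q_\pm$ of laws $P^{\otimes n}$, with $P\in\cP\big(n(\log n)^\delta;F_\pm\big)$ in a common dimension $p\le n(\log n)^\delta$, such that
\[
\|\Q_+-\Q_-\|\lesssim 1/n .
\]
In these models, the condition number of $\Sigma$ and each moment $\sup_{\|u\|_2=1}\E|u\T x|^s$ are bounded as $n\to\infty$.
\end{theorem}

\paragraph{Remarks.} In the construction, the signal $x\T\beta$ masks the frequencies at which $F_+$ and $F_-$ differ. The signal is split among $m$ blocks of coordinates, in such a way that the mask stays in place unless something is learned from every block. Information from $Y$ has to pass through the blocks in order, and it loses a factor of order $n/p$ at each one. When $(p/n)^m$ exceeds a fixed power of $\log n$, too little reaches the last block.

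\subsection{The threshold for bootstrap consistency}

For a law $G$ and a contrast with $v_\rho(c)>0$, define the normalized error
\[
\mathcal E_\rho(G;c)=d_2\big(\Phi_\rho(F_0;c),\,G\big)\big/\sqrt{v_\rho(c)} .
\]

\begin{theorem}[exact threshold]\label{thm:main}
Let $(r_n)$ be a sequence of positive numbers.

\noindent(i) Suppose $r_n\le n(\log n)^{o(1)}$, and compute $\hat F$ with $L=L_n$ from Theorem~\ref{thm:upper}. Then for every $F_0$ as in A\ref{A2}, uniformly over $P\in\cP(r_n;F_0)$,
\[
\E\,d_2^2(\hat F,F_0)\to0\qquad\text{and}\qquad
\E\Big[\sup_{\rho\ge0}\ \sup_{c:\,v_\rho(c)>0}\mathcal E^2_\rho\big(\Phi_\rho(\hat F;c);c\big)\Big]\to0 .
\]
(ii) Otherwise, there are laws $F_\pm$ as in A\ref{A2} and a constant $\kappa>0$ such that, for any random laws $\hat G$ and any $\rho\ge0$ computed from the data,
\[
\limsup_{n\to\infty}\ \max_{F_0\in\{F_+,F_-\}}\ \sup_{P\in\cP(r_n;F_0)}\P\big(\mathcal E_\rho(\hat G;X_1)\ge\kappa\big)\ \ge\ \tfrac12 .
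\]
The same holds with $d_2(\hat G,F_0)$ in place of $\mathcal E_\rho(\hat G;X_1)$.
\end{theorem}

\paragraph{Remarks.} With $r_n=n\log\log n$, a single procedure covers every sequence with $p=O(n)$. If the eigenvalues of $\Sigma$ decay like $j^{-\eta}$ with $\eta<1$, the same procedure covers $p=O(n^{1/(1-\eta)})$. The unit bounds on $\|\beta\|_2$, $\|\Sigma\|_{\rm op}$ and $\sigma$ are only a normalization. If these are bounded by unknown constants, one can run the algorithm on $(X/K_n,Y/K_n^2)$ with $K_n=L_n^{1/32}$ and scale the result back.

To pass from $\Phi_\rho$ to the uncentered law $\Psi_\rho$, one adds $\bias_\rho^2(c)/v_\rho(c)$ to the squared error, as in~\cite[Theorem 1]{lopes}. Suppose $c$ lies in the row space of $X$, and put $u=(X\T X+\rho I)^+c$. Then $\bias_\rho(c)=-\rho u\T\beta$ and $v_\rho(c)=\sigma^2\|Xu\|_2^2$. The added term is therefore at most $\rho^2/(\sigma s_+)^2$, where $s_+$ is the smallest nonzero singular value of $X$. Under the observable condition $\rho=o(s_+)$, RB thus approximates $\Psi_\rho(F_0;c)$ for all such $c$ at once, including the $n$ mean response contrasts $c=X_i$.

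\subsection{Confidence intervals for mean responses, with bias included}

When ridge regression is tuned for prediction, its bias is generally as large as its standard deviation. Theorem~\ref{thm:upper} still gives valid intervals, if coverage is averaged over the design point.

\begin{corollary}\label{cor:ci}
Let $P\in\cP'(r_n)$, where $r_n$ satisfies~\eqref{threshold}, and fix $\alpha\in(0,1)$. Set aside $n'=\lfloor n/\log\log n\rfloor$ observations. Let $\hat g$ be any predictor fitted to the others, with $\int\hat g^2dP=O_{\P}(1)$. There is a sequence $L_n\to\infty$, depending only on $(r_n)$, for which the following holds. Compute $\hat H_{\hat g}$ from the $n'$ observations, put $h_n=L_n^{-1/8}$, and let $[t_1,t_2]$ be a shortest interval with $\hat H_{\hat g}$-mass at least $1-\alpha-2h_n$. Then, with probability tending to $1$,
\[
\P\Big(\hat g(x)-t_2-h_n\le x\T\beta\le\hat g(x)-t_1+h_n\ \Big|\ X,Y\Big)\ \ge\ 1-\alpha-4h_n,
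\]
and this interval is at most $4h_n$ longer than any interval $[\hat g(x)-s_2,\hat g(x)-s_1]$, with $s_1,s_2$ not depending on $x$, that has conditional coverage at least $1-\alpha$.
\end{corollary}

\section{Scope of the results}\label{sec:limits}

These theorems locate the boundary of what is possible, and they do not provide a practical method. The tuning in Section~\ref{sec:method} was chosen to keep the proofs short, and it takes effect only at astronomically large sample sizes. For this reason we report no simulations. The laws in Theorem~\ref{thm:lower} have all moments but are not sub-exponential, so the threshold may be higher for light-tailed subclasses. Finally, some joint bound on $\beta$ and $\Sigma$ is necessary. Without one, even $\sigma^2$ cannot be estimated when $p/n$ is a large constant~\cite{kv}.

\appendix

\section{Proof of Lemma~\ref{lem:rule}}\label{app:rule}

\paragraph{The kernel.} The density~\eqref{korovkin} has the form $\frac1{2\pi}(1+2\sum_{j=1}^k\gamma_j\cos j\phi)$, with $\gamma_j=\E\cos j\phi\in[-1,1]$. The numbers $s_j=\sin\frac{(j+1)\pi}{k+2}$ satisfy $s_{-1}=s_{k+1}=0$ and $s_{j-1}+s_{j+1}=2s_j\cos\frac\pi{k+2}$. Hence $\gamma_1=\sum_j s_js_{j+1}/\sum_j s_j^2=\cos\frac\pi{k+2}$. Since $\sin^2\phi\le2(1-\cos\phi)$, we get
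\[
\E(1-\cos\phi)\le\frac{\pi^2}{2k^2},\qquad \E|\sin\phi|\le\frac\pi k .
\]
Let $q=(1-\cos\theta)/2$ and $Q=(1-\cos(\theta+\phi))/2$. Then $2(Q-q)=\cos\theta\,(1-\cos\phi)+\sin\theta\sin\phi$ and $|\sin\theta|\le2\sqrt q$, so
\begin{equation}\label{jackson}
\E|Q-q|\le\pi\big(\sqrt q/k+1/k^2\big).
\end{equation}
Let $T_j$ be the $j$th Chebyshev polynomial. For bounded $h$, substitute $\psi=\theta+\phi$ and drop the terms that are odd in $\psi$ to obtain
\[
\E h(Q)=\frac1{2\pi}\int_{-\pi}^\pi h\Big(\frac{1-\cos\psi}2\Big)\Big(1+2\sum_{j=1}^k\gamma_j\cos(j\psi)\,T_j(1-2q)\Big)d\psi .
\]
This gives the expansion $J_k(q)=\sum_jq^jJ_{k,j}$. The polynomial $T_j(1-2q)$ has only positive roots, so its coefficients alternate in sign, and their absolute values sum to $T_j(3)\le6^j$. Thus $\sum_j\|J_{k,j}\|\le1+2\sum_{j=1}^k6^j\le13^k$. Because $J_k(q)$ has mass $1$ for all $q\in[0,1]$, the measure $J_{k,0}$ has mass $1$ and the other $J_{k,j}$ have mass $0$. The claims about the support, mass and norm of $\Lambda$ follow. They use only the bound $|\Lambda_jq^\pm|\le M$.

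\paragraph{The expectation.} By independence, the mean of~\eqref{rule} is $J_k(\mu q^+)\otimes J_k(\mu q^-)$. This is a probability measure, since $\mu q^\pm\in[0,1]$. Put $\chi=B(q^+-q^-)$. The derivatives of $w^+$ and $-w^-$ are positive and sum to $1$, so $\chi$ is $1$-Lipschitz. Also $w^+-w^-=w$, $w^\pm\le\sqrt{1+w^2}$, and $0\le w^\pm-Bq^\pm(w)\le(w^\pm)^2/(2B)$. Therefore
\[
|\mu\chi-\E W|\le e+\frac{1+\E W^2}{2B},\qquad \mu q^\pm\le\frac{1+\E|W|+e}B .
\]
Applying~\eqref{jackson} to both factors bounds $\int|w-\mu\chi|\,\mu'(dw)$ by the last term of~\eqref{rulebound}. \qed

\section{Proof of Theorem~\ref{thm:upper}}\label{app:upper}

Fix $L$. Implied constants may depend on $L$, and all asymptotic statements are uniform in $p$, $P$ and $g$. Both versions of A\ref{A3} give $\E[x\ve_0]=0$, $\E\ve_0^2\le1$ and $\E y^2\le2$. The choice of $\delta_L$ gives $N_1\lesssim S^{2\cdot20^L}\lesssim\sqrt{\log n}$. Every batch has size at least $m_1$, and for large $n$,
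\[
1\le\lambda:=D/m_1\le\log n .
\]
Iterating the norm bound in Lemma~\ref{lem:rule} gives
\begin{equation}\label{tv}
\|\Lambda^x\|\le T:=13^{N_1+\dots+N_L}=n^{o(1)} .
\end{equation}

\subsection{The trimming sets}

We first pass to an idealized algorithm. It is the same as the original, except that the constraint $|x\T b_{\ell-1}|\le2\tau_\ell$ is added to the definition of $A_\ell$. Here $b_0=0$ and
\[
b_\ell=b_{\ell-1}+\int x(y-x\T b_{\ell-1})1_{A_\ell}\,dP
\]
are the population iterates. The objects $A_1,b_1,\tilde b_1,A_2,\dots$ are defined in this order, and from now on these symbols refer to the idealized algorithm. On $A_\ell$ we have $|y-x\T b_{\ell-1}|\le3\tau_\ell$. Put $\Sigma_\ell=\int xx\T1_{A_\ell}\,dP$, so that $0\preceq\Sigma_\ell\preceq I$, and let $\hat\Sigma_\ell$ be the corresponding batch average.

\begin{lemma}\label{lem:moments}
Condition on $A_1,\dots,A_\ell$. Let $\hat b_1,\dots,\hat b_\ell$ be the iterates obtained from $\hat b_0=0$ with these sets and new batches of size at least $m_1$. For every $s\ge2$ and every fixed $u\in\R^p$,
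\[
\big(\E\|(I-\hat\Sigma_\ell)u\|_2^s\big)^{1/s}\le C\lambda\|u\|_2,\qquad
\big(\E|u\T(\hat b_\ell-b_\ell)|^s\big)^{1/s}\le C\tau_\ell\lambda^\ell\,\|u\|_2/\sqrt D,
\]
where $C$ depends only on $s$ and $L$.
\end{lemma}

\begin{proof}
The vector $xx\T u1_{A_\ell}$ has root mean square norm at most $\sqrt D\|u\|_2$, and its norm is at most $D\|u\|_2$. So the first bound follows from Lemma~\ref{lem:rosenthal}. For the second, write
\[
\hat b_\ell-b_\ell=(I-\hat\Sigma_\ell)(\hat b_{\ell-1}-b_{\ell-1})+\xi_\ell,
\]
where $\xi_\ell$ is the centered batch average of $x(y-x\T b_{\ell-1})1_{A_\ell}$. Lemma~\ref{lem:rosenthal} bounds the $L^s$ norm of $u\T\xi_\ell$ by a constant times $\tau_\ell\|u\|_2(m_1^{-1/2}+\sqrt D/m_1)\le2\tau_\ell\lambda\|u\|_2/\sqrt D$. For the other term, condition on the $\ell$th batch, apply the induction hypothesis to the vector $(I-\hat\Sigma_\ell)u$, and then use the first bound.
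\end{proof}

Define $E_\ell=\{(x,y):\|x\|_2^2\le D,\ |x\T(\tilde b_{\ell-1}-b_{\ell-1})|>\tau_\ell/2\}$. The set $E_1$ is empty. Since $\tau_\ell/\tau_{\ell-1}=n^{1/(20L)}$, Lemma~\ref{lem:moments} with $s=60L$ and Markov's inequality give
\begin{equation}\label{exceptional}
\E\,P(E_\ell)\lesssim n^{-2}.
\end{equation}
The observations to which $1_{A_\ell}$ is applied are independent of $E_\ell$. If none of them falls in $E_\ell$, for any $\ell$, then by induction the added constraints change nothing. So the two algorithms agree with probability $1-O(1/n)$. In all cases, their functions $\tilde H$ differ by at most $4TB_L=n^{o(1)}$ in $L^1(\R)$, because $\Lambda^x$ has mass $1$ and is supported on $[-B_L,B_L]$. It is therefore enough to bound $\E\int|\tilde H-H_g|\,dt$ for the idealized algorithm.

\subsection{The population iterates}

\begin{lemma}\label{lem:gd}
The average $\bar b=\frac1L\sum_{\ell=1}^Lb_\ell$ satisfies $\E|x\T(\bar b-\beta)|\le2/\sqrt L+o(1)$.
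\end{lemma}

\begin{proof}
Put $e_\ell=b_\ell-\beta$ and $\zeta_\ell=\int x\ve_01_{A_\ell}\,dP$. Then $e_\ell=(I-\Sigma_\ell)e_{\ell-1}+\zeta_\ell$. The Cauchy--Schwarz inequality gives $\|\zeta_\ell\|_2\le1$, and so $\|e_\ell\|_2\le\ell+1$.

The complement of $A_\ell$ is covered by $E_\ell$ and the three sets $\{\|x\|_2^2>D\}$, $\{|y|>\tau_1\}$ and $\{|x\T b_{\ell-1}|>\tau_\ell/2\}$. Since $\tr(\Sigma)/D\le(\log n)^{-\delta_L}$, Markov's inequality and~\eqref{exceptional} show that $\pi_\ell:=P(A_\ell^c)$ satisfies $\E\pi_\ell\to0$.

Next we show that $\|\zeta_\ell\|_2\le\pi_\ell^{1/4}$. Let $u$ be a unit vector. All constraints in $A_\ell$ other than $|y|\le\tau_1$ involve $x$ alone, so A\ref{A3}(a) gives
\[
|u\T\zeta_\ell|\le\int|u\T x|\,|\ve_0|\,1\{|y|>\tau_1\}\,dP\le\pi_\ell^{1/2}.
\]
Under A\ref{A3}(b), we have $|u\T\zeta_\ell|=|\int u\T x\,\ve_01_{A_\ell^c}\,dP|\le\pi_\ell^{1/4}$ by H\"older's inequality.

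Because $(I-\Sigma_\ell)^2\preceq I-\Sigma_\ell$,
\[
\|e_\ell\|_2^2\le\|e_{\ell-1}\|_2^2-e_{\ell-1}\T\Sigma_\ell e_{\ell-1}+(2L+1)\|\zeta_\ell\|_2 .
\]
Summing gives $\E\|e_L\|_2^2+\sum_{\ell=1}^L\E[e_{\ell-1}\T\Sigma_\ell e_{\ell-1}]\le1+o(1)$. Splitting the integral over $A_\ell$ and its complement gives
\[
\int|x\T e_{\ell-1}|\,dP\le(e_{\ell-1}\T\Sigma_\ell e_{\ell-1})^{1/2}+L\sqrt{\pi_\ell}.
\]
Hence $\sum_{\ell<L}\E|x\T e_\ell|\le\sqrt L+o(1)$. Also $\E|x\T e_L|\le1+o(1)$, and dividing by $L$ completes the proof.
\end{proof}

\subsection{The bias of the signed estimate}

\begin{lemma}\label{lem:bias}
Let $\bar H(t)$ be the conditional mean of $\tilde H(t)$ given the pilot data. Then $\bar H$ is a distribution function, and $\E\,d_1(\bar H,H_g)\le2/\sqrt L+o(1)$.
\end{lemma}

\begin{proof}
For a node $\nu$, let $\cF_\nu$ be generated by the pilot data, the fresh point $x$, and the batches of $\nu$ and its ancestors. Let $\mu_\nu$ be the conditional mean, given $\cF_\nu$, of the signed measure assigned to $\nu$. Let $W_\nu=\E[x\T\hat b_\omega|\cF_\nu]$, where $\omega$ is any leaf in the subtree of $\nu$.

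Suppose $\nu$ has level $\ell$. The steps are independent affine maps, so $W_\nu=x\T\frac1L\sum_jb_j'$, where the iterates $b_j'$ use population steps for $j<\ell$ and batch steps for $j\ge\ell$. In particular, $W_{\rm root}=x\T\bar b$. Put $e_j'=b_j'-\beta$. For a batch step, given $e'_{j-1}$, the mean of $e_j'$ has norm at most $\|e_{j-1}'\|_2+1$, and the trace of its covariance is at most $(D/m_j)(1+\|e_{j-1}'\|_2^2)$. Thus
\[
1+\E\|e_j'\|_2^2\le(3+D/m_j)\big(1+\E\|e_{j-1}'\|_2^2\big).
\]
Summing the geometric series in the exponents gives $D/m_j\lesssim SN_j\lesssim k_j^{20/19}$ and $\prod_{j\ge\ell}k_j\le k_\ell^{20/19}$. Since $(20/19)^2<9/8$, for $\ell\le L$ we obtain
\begin{equation}\label{secondmoment}
V_\ell:=\E W_\nu^2\lesssim k_\ell^{9/8}.
\end{equation}
The much smaller batches below level $\ell$ do not enter this bound.

We show by induction on the level that $\mu_\nu$ is a probability measure, and we bound $\Delta_\ell=\E\int|w-W_\nu|\,\mu_\nu(dw)$. At a leaf, $\mu_\nu$ is the unit mass at $W_\nu$, so $\Delta_1=0$. Now let $\nu$ have level $\ell+1$, and let $\nu'$ be one of its children. Given $\cF_\nu$, the signed measures of the children are i.i.d., and their mean is the probability measure $\E[\mu_{\nu'}|\cF_\nu]$. Apply Lemma~\ref{lem:rule} conditionally on $\cF_\nu$, with $W=W_{\nu'}$. The conditional mean of $W$ is $W_\nu$. Coupling $W_{\nu'}$ with a draw from $\mu_{\nu'}$ shows that the quantity $e$ in the lemma has expectation at most $\Delta_\ell$. By Jensen's inequality,
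\[
\Delta_{\ell+1}\le\Delta_\ell+\frac{1+V_\ell}{2B_\ell}+2\pi\Big(\frac{\sqrt{B_\ell(1+\sqrt{V_\ell}+\Delta_\ell)}}{k_\ell}+\frac{B_\ell}{k_\ell^2}\Big).
\]
With $B_\ell=k_\ell^{5/4}$ and~\eqref{secondmoment}, this gives $\Delta_{\ell+1}\le\Delta_\ell+O(k_\ell^{-3/32})$ inductively. Each $k_\ell$ tends to infinity, so $\Delta_{L+1}\to0$.

Finally, $\bar H$ is the conditional law of $g(x,y)-w$ given the pilot data, where $w$ is drawn from $\mu_{\rm root}$. Hence $\E\,d_1(\bar H,H_g)\le\Delta_{L+1}+\E|x\T(\bar b-\beta)|$, and Lemma~\ref{lem:gd} applies.
\end{proof}

\subsection{The variance of the signed estimate}

\begin{lemma}\label{lem:var}
Conditionally on the pilot data, $\sup_t\var\tilde H(t)\le n^{-2/5+o(1)}$.
\end{lemma}

\begin{proof}
Fix $t$. Write $\varphi(x,y;w)$ for the mass that the root measure gives to $[g(x,y)-t,\infty)$ when the leaves carry unit masses at $w=(w_\omega)\in\R^{N_1}$. Each leaf enters through one number, either $q^+(w_\omega)$ or $q^-(w_\omega)$. As a function of these numbers, $\varphi$ is affine in each one and is bounded by $T$ on $[0,1]^{N_1}$. The first two derivatives of $q^\pm$ are bounded by $1$ and $2$. So all first and second partial derivatives of $\varphi$ in $w$ are bounded by $4T$.

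Given the tree batches, $\tilde H(t)$ has variance at most $3T^2/n$, and its mean is
\[
\Gamma=\int\varphi\big(x,y;(x\T\hat b_\omega)_\omega\big)\,dP .
\]
Reveal the tree batches one at a time, in order of increasing level. Then $\var\Gamma$ is the sum of the variances of at most $LN_1=n^{o(1)}$ martingale increments. Consider the increment at a node $\nu$ of level $\ell$, and condition on the batches revealed earlier. For each leaf $\omega$ in the subtree of $\nu$, the iterate $\hat b_{\omega,\ell-1}$ is now fixed. The batch at $\nu$ affects $\Gamma$ only through its average $\xi=(\xi_\omega)$ of the stacked vector
\[
Z(x,y)=\big(x(y-x\T\hat b_{\omega,\ell-1})1_{A_\ell}\big)_\omega .
\]
Indeed, for these leaves $\hat b_\omega=a_\omega+\Pi\xi_\omega$, where $a_\omega$ does not involve the batch at $\nu$, and
\[
\Pi=\frac1L\sum_{j=\ell}^L(I-\hat\Sigma_j)\cdots(I-\hat\Sigma_{\ell+1}).
\]
(The term $j=\ell$ is the identity.) The matrix $\Pi$ depends only on the ancestors of $\nu$, which are still unrevealed. Lemma~\ref{lem:moments} gives $\E(x\T\Pi u)^2\le\E\|\Pi u\|_2^2\lesssim\lambda^{2L}\|u\|_2^2$ for each fixed $u$.

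Let $f(\xi)$ be the result of averaging $\Gamma$ over the batches revealed after $\nu$. By the chain rule and the last bound, the gradient of $f$ and the operator norm of its Hessian are everywhere bounded by a deterministic number $K\lesssim TN_1\lambda^{2L}=n^{o(1)}$. Write $m=m_\ell$ and $\xi=\frac1m\sum_iZ_i$, and put $\xi^{(i)}=\xi-Z_i/m$. Then
\[
|f(\xi)-f(\xi^{(i)})|\le\frac{|\nabla f(\xi^{(i)})\T Z_i|}m+\frac{K\|Z_i\|_2^2}{2m^2},
\]
and $\xi^{(i)}$ is independent of $Z_i$. The Efron--Stein inequality (Lemma~\ref{lem:standard}) gives
\[
\var f(\xi)\le2K^2\Big(\frac1m\sup_{\|u\|_2=1}\int(u\T Z)^2dP+\frac1{m^3}\int\|Z\|_2^4\,dP\Big).
\]

To bound the integrals, put $R=\sum_\omega(y-x\T\hat b_{\omega,\ell-1})^21_{A_\ell}$ and $\bar R=(\int R^2dP)^{1/2}$. We have $\|Z\|_2^2\le DR$ and $(u\T Z)^2\le R\sum_\omega(u_\omega\T x)^2$. The last sum has mean at most $1$ and is at most $D$ on $A_\ell$. So the Cauchy--Schwarz inequality gives
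\[
\var f(\xi)\le2K^2\big(\bar R\sqrt D/m+\bar R^2D^2/m^3\big).
\]
By Lemma~\ref{lem:moments} with $s=4$, we have $\E\bar R^2\lesssim N_1^2\tau_L^4\lambda^{4L}=n^{1/5+o(1)}$. Since $D$ and $m$ are both $n^{1+o(1)}$, the expectation of the last display is at most $n^{-2/5+o(1)}$.
\end{proof}

\subsection{Putting the pieces together}

Lemma~\ref{lem:var} bounds the integral of $\E|\tilde H-\bar H|$ over $|t|\le n^{1/10}$ by $n^{-1/10+o(1)}$. For the remaining $t$, the mass and support of $\Lambda^x$, together with~\eqref{tv}, give
\[
\E|\tilde H(t)-\bar H(t)|\le2T\,\P\big(|g(x,y)|+B_L\ge|t|\big)\le n^{o(1)}/t^2 .
\]
Thus $\E\int|\tilde H-\bar H|\,dt\to0$, and Lemma~\ref{lem:bias} gives $\E\int|\tilde H-H_g|\,dt\le2/\sqrt L+o(1)$. The definition of $\hat H_g$ implies $d_1(\hat H_g,H_g)\le2\int|\tilde H-H_g|\,dt+1/n$, which proves the first claim.

For the second claim, choose $n_1<n_2<\cdots$ so that whenever $n\ge n_L$, we have $r_n\le n(\log n)^{\delta_L}$ and the supremum in the first claim is at most $5/\sqrt L$. Then take $L_n=\max\{L:n_L\le n\}$. \qed

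\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

The notation in this appendix is independent of the algorithm, and constants may depend on $\delta$. Put
\[
m=\lceil8/\delta\rceil+1,\qquad d=\lfloor n(\log n)^\delta/m\rfloor,\qquad p=md,\qquad t=4\log^2n .
\]

\subsection{The two families of models}

We start from a classical band-limited density~\cite{ingham}. Let $a_j=j^{-4/3}/8$, and let $f(v)$ be proportional to $\prod_{j\ge1}(\sin(a_jv)/(a_jv))^2$. This product is the characteristic function of a sum of independent uniform variables, and the sum lies in $[-1,1]$ because $2\sum_ja_j\le1$. At least $\lfloor(|v|/8e)^{3/4}\rfloor$ of the factors are at most $e^{-2}$. Hence $f$ is a bounded even density with $\int e^{\sqrt{|v|}}f(v)\,dv<\infty$, and its Fourier transform is supported in $[-1,1]$. Define the probability densities
\[
f_\pm(v)=f(v)\big(1\pm\cos((m+2)v)\big).
\]
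Their Fourier transforms agree near $0$ and differ at $m+2$. So the symmetric laws $F_\pm=f_\pm*N(0,2m)$ are distinct and have the same moments.

Fix unit vectors $\theta_1,\dots,\theta_m\in\R^d$. To generate one observation, draw the following independent variables: $M_0,\dots,M_{m-1}$ from $f$; $\gamma_0,\dots,\gamma_{m-1}$ from $N(0,1)$; $G_1,\dots,G_m$ from $N(0,I_d)$; and $\zeta$ from $f_\pm$. With $c_\ell=2(m-\ell)$, put
\[
A_\ell=M_\ell+(c_\ell-1)\gamma_\ell,\qquad B_\ell=M_\ell+c_\ell\gamma_\ell\qquad(0\le\ell<m),
\]
and put $A_m=B_m=0$. The observation is $x=(x^{(1)},\dots,x^{(m)})$ and $y$, where
\[
U_\ell=A_{\ell-1}-B_\ell,\qquad x^{(\ell)}=U_\ell\theta_\ell+G_\ell,\qquad y=B_0+\zeta .
\]

We check that this is a linear model with $\beta=(\theta_1,\dots,\theta_m)$. Since $\sum_\ell U_\ell=B_0-\sum_\ell\gamma_\ell$,
\[
y-x\T\beta=\zeta+Z,\qquad Z=\sum_{\ell=0}^{m-1}\gamma_\ell-\sum_{\ell=1}^m\theta_\ell\T G_\ell\sim N(0,2m).
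\]
The covariance of $Z$ with the Gaussian part of $x^{(\ell)}$ is $(c_{\ell-1}-1-c_\ell)\theta_\ell-\theta_\ell=0$. Therefore $\zeta+Z$ is independent of $x$, and its law is $F_\pm$.

We have $\E e^{\sqrt{|U_\ell|}}<\infty$, and the eigenvalues of $\Sigma$ lie between $1$ and $1+\sum_\ell\E U_\ell^2$. The claimed bounds on moments and on the condition number follow. After dividing $x$ and $y$ by suitable constants, and rescaling $F_\pm$ accordingly, the model belongs to $\cP(p;F_\pm)$. This does not affect total variation, so we continue with the unscaled model. Let $\Q_\pm$ be the law of $n$ observations when the $\theta_\ell$ are drawn once, independently and uniformly from $\{\pm d^{-1/2}\}^d$.

\subsection{Changing one observation at a time}

We pass from $\Q_+$ to $\Q_-$ by changing the law of $\zeta$ in one row at a time. It is enough to show that each change moves the law of the data by $O(n^{-2})$ in total variation. Fix the row $i$ that is being changed.

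Let $\mathbf A_\ell,\mathbf B_\ell\in\R^{n-1}$ collect the variables $A_\ell,B_\ell$ of the other rows, and let $K=1+\max_\ell\E[A_\ell^4+B_\ell^4]$. By a fourth moment bound for centered i.i.d.\ sums, the events
\begin{equation}\label{l4}
\|\mathbf A_\ell\|_4^4+\|\mathbf B_\ell\|_4^4\le Kn
\end{equation}
fail with probability $O(n^{-2})$, so we may condition on all of them. After this conditioning, the pairs $(\mathbf A_\ell,\mathbf B_\ell)$ are still independent across $\ell$. The law of each pair is still invariant under changing the sign of any one coordinate in both vectors.

In row $i$, write $v=U_m=M_{m-1}+\gamma_{m-1}$ and $\kappa_\ell=M_\ell-v$. We reveal the extra information
\[
\omega=(\gamma_0,\dots,\gamma_{m-1},\kappa_0,\dots,\kappa_{m-2})
\]
about this row, which can only increase total variation. It determines $\kappa_{m-1}=-\gamma_{m-1}$ and the values $u_1,\dots,u_{m-1}$ of $U_1,\dots,U_{m-1}$ in row $i$. Call $\omega$ \emph{good} if $\max_{\ell<m}|u_\ell|\le t$.

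Let $\cD_0$ consist of the responses other than $Y_i$. For $\ell\ge1$, let $\cD_\ell$ consist of $\cD_{\ell-1}$ and the $\ell$th block of the design, with row $i$ omitted when $\ell=m$. Thus $\cD_m$ contains all the data except $Y_i$ and $X_i^{(m)}$. Given $\omega$, the pair $(\theta_m,\cD_m)$ is independent of $(Y_i,v)$, and its law is not affected by the change in row $i$.

\subsection{The last block is almost hidden}

\begin{lemma}\label{lem:overlap}
Condition on a good $\omega$, and let $\theta_m,\theta_m'$ be independent draws from the posterior given $\cD_m$. For all large $n$, we have $\P(|\theta_m\T\theta_m'|>t^{-2})\le e^{-\sqrt n}$.
\end{lemma}

\begin{proof}
Let $\E_\ell$ denote expectation when $\cD_\ell$ is drawn first, followed by two conditionally independent copies of the latent variables, marked by the absence or presence of a prime. Put $R_\ell=\mathbf A_\ell\T\mathbf A_\ell'$ and $q_\ell=\theta_\ell\T\theta_\ell'$, with $q_0=0$. With $c=1/(192K)$, define
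\[
\Gamma_\ell=\log\E_\ell\exp\big(cR_\ell^2/n+cd\,q_\ell^2\big).
\]
By~\eqref{l4} we have $R_0^2\le Kn^2$, so $\Gamma_0\le cKn$.

Let $\ell\ge1$. The new block in $\cD_\ell$ is $\mathbf U_\ell\theta_\ell\T$ plus a standard Gaussian matrix. Here $\mathbf U_\ell$ is $\mathbf A_{\ell-1}-\mathbf B_\ell$, with the extra entry $u_\ell$ when $\ell<m$. Let $\Theta=(\mathbf A_{\ell-1},\mathbf A_\ell,\mathbf B_\ell,\theta_\ell)$, and let $\nu$ be its law given $\cD_{\ell-1}$. Let $W_\Theta$ be the likelihood ratio of the block with respect to the standard Gaussian law $Q$, and put $\bar W=\int W_\Theta\,d\nu$. The posterior given $\cD_\ell$ is $(W_\Theta/\bar W)\,d\nu$. For any $h(\Theta,\Theta')\ge0$, two applications of Jensen's inequality give
\begin{equation}\label{replica}
\E_\ell h\le\E\int\bar W\Big(\iint h^2\frac{W_\Theta W_{\Theta'}}{\bar W^2}\,d\nu\,d\nu\Big)^{1/2}dQ
\le\Big(\E_{\ell-1}\big[h^2\exp(q_\ell\,\mathbf U_\ell\T\mathbf U_\ell')\big]\Big)^{1/2},
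\end{equation}
where we used $\int W_\Theta W_{\Theta'}\,dQ=\exp(q_\ell\mathbf U_\ell\T\mathbf U_\ell')$.

With the convention $u_m=0$, we can write $\mathbf U_\ell\T\mathbf U_\ell'=R_{\ell-1}+Z_1+Z_2+Z_3+u_\ell^2$, where
\[
Z_1=-\mathbf A_{\ell-1}\T\mathbf B_\ell',\qquad Z_2=-\mathbf B_\ell\T\mathbf A_{\ell-1}',\qquad Z_3=\mathbf B_\ell\T\mathbf B_\ell' .
\]
The inequality $qz\le dq^2/32+8z^2/d$ then gives
\[
q_\ell\,\mathbf U_\ell\T\mathbf U_\ell'\le\frac{dq_\ell^2}{32}+\frac{40}d\big(R_{\ell-1}^2+Z_1^2+Z_2^2+Z_3^2+t^4\big).
\]
Under $\E_{\ell-1}$, the two copies of $(\mathbf A_\ell,\mathbf B_\ell,\theta_\ell)$ have their prior law, and they are independent of each other and of $(\mathbf A_{\ell-1},\mathbf A_{\ell-1}')$. By sign invariance and~\eqref{l4}, each of $R_\ell,Z_1,Z_2,Z_3$ is a mixture of Rademacher sums whose squared coefficients add up to at most $Kn$. Also $q_\ell$ is a Rademacher sum of variance $1/d$. Since $d/n\to\infty$, Lemma~\ref{lem:standard}(b) shows that for large $n$, each of the five variables
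\[
\exp(12cR_\ell^2/n),\qquad\exp\big((12c+\tfrac6{32})dq_\ell^2\big),\qquad\exp(240Z_j^2/d)\quad(j=1,2,3)
\]
has $\E_{\ell-1}$-mean at most $\sqrt2$. Once $240n\le cd$, Jensen's inequality also gives
\[
\log\E_{\ell-1}\exp(240R_{\ell-1}^2/d)\le\frac{240n}{cd}\,\Gamma_{\ell-1}.
\]
Take $h=\exp(cR_\ell^2/n+cdq_\ell^2)$ in~\eqref{replica}, and apply H\"older's inequality with six equal exponents. Since $t^4/d\to0$, this yields
\[
\Gamma_\ell\le1+\frac{20n}{cd}\,\Gamma_{\ell-1}.
\]
Therefore $\Gamma_m\lesssim1+n(n/d)^m\lesssim n(\log n)^{-8}$. By Markov's inequality, the probability in the lemma is at most $\exp(\Gamma_m-cd/t^4)$. As $d/t^4\asymp n(\log n)^{\delta-8}$, the result follows.
\end{proof}

\subsection{Putting the pieces together}

In row $i$, the triple $(\omega,Y_i,v)$ is a linear image of $(M_0,\dots,M_{m-1},\gamma_0,\dots,\gamma_{m-1},\zeta)$ with unit Jacobian. Its density is
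\[
p_\pm(\omega,y,v)=\varphi(\gamma)\,f_\pm(y-c_0\gamma_0-\kappa_0-v)\prod_{\ell=0}^{m-1}f(v+\kappa_\ell),
\]
where $\varphi$ is the standard Gaussian density on $\R^m$. Put $\Delta=p_+-p_-$. As a function of $v$, it is a multiple of a product of $m+1$ translates of $f$ and a cosine of frequency $m+2$. Its Fourier transform therefore vanishes on $(-1,1)$, and so
\begin{equation}\label{vanish}
\int v^j\Delta(\omega,y,v)\,dv=0\qquad\text{for all }j\ge0 .
\end{equation}

Given $(\omega,Y_i,v,\cD_m)$, the block $X_i^{(m)}$ has density
\[
W_v(z)=\E\big[\exp(v\theta_m\T z-v^2/2)\,\big|\,\omega,\cD_m\big]
\]
with respect to $N(0,I_d)$. The total variation norm that we must bound is thus at most
\[
\iint\E\Big[\Big\|\int\Delta(\omega,y,v)W_v\,dv\Big\|_{L^1}\ \Big|\ \omega\Big]\,d\omega\,dy ,
\]
where the norm is taken under $N(0,I_d)$. Since $\P(\max_\ell|U_\ell|>t)\lesssim e^{-\sqrt t}=n^{-2}$, we may restrict the integrals to good $\omega$ and $|v|\le t$ at a cost of $O(n^{-2})$.

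Put $\mu_j(\omega,y)=\int_{-t}^tv^j\Delta\,dv$. Let $\langle\cdot\rangle$ denote the average over two posterior draws given $(\omega,\cD_m)$, and let $q=\theta_m\T\theta_m'$. The $L^2$ inner product of $W_v$ and $W_{v'}$ is $\langle e^{vv'q}\rangle$, so
\[
\Big\|\int_{-t}^t\Delta\,W_v\,dv\Big\|_{L^1}\le\Big(\sum_{j\ge0}\frac{\langle q^j\rangle\mu_j^2}{j!}\Big)^{1/2}\le\sum_{j\ge0}\frac{\langle|q|^j\rangle^{1/2}|\mu_j|}{\sqrt{j!}} .
\]
Put $I_j=\iint|\mu_j|\,d\omega\,dy$. By Lemma~\ref{lem:overlap} and $|q|\le1$, it remains to show that
\begin{equation}\label{series}
\sum_{j\ge0}\big(t^{-j}+e^{-\sqrt n/2}\big)\frac{I_j}{\sqrt{j!}}\lesssim n^{-2}.
\end{equation}
We have $I_j\le2t^j$ directly, and $I_j\le2\E[|U_m|^j1\{|U_m|>t\}]$ by~\eqref{vanish}. If $j\le\log n=\sqrt t/2$ and $|v|>t$, then
\[
(|v|/t)^j\le\exp\big(2j(\sqrt{|v|/t}-1)\big)\le e^{\sqrt{|v|}-\sqrt t}.
\]
So $t^{-j}I_j\lesssim n^{-2}$, uniformly over $j\le\log n$. The remaining terms of the form $t^{-j}I_j/\sqrt{j!}$ add up to at most $2\sum_{j>\log n}1/\sqrt{j!}\lesssim n^{-2}$. Finally, the Cauchy--Schwarz inequality gives $\sum_jt^j/\sqrt{j!}\le\sqrt2\,e^{t^2}$, and $e^{t^2-\sqrt n/2}\lesssim n^{-2}$. This proves~\eqref{series}. All bounds are uniform in $i$, and summing over the rows gives $\|\Q_+-\Q_-\|\lesssim1/n$. \qed

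\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:ci}}

\paragraph{Theorem~\ref{thm:main}(i).} Let $g(x,y)=y$ and $M=L_n^{1/4}$, and write $G^M$ for the law of a draw from $G$ clipped to $[-M,M]$. Clipping is $1$-Lipschitz, so Theorem~\ref{thm:upper} gives
\[
\E\,d_2^2(\hat H_g^M,F_0^M)\le2M\,\E\,d_1(\hat H_g,F_0)\le10L_n^{-1/4}.
\]
Also $d_2(F_0^M,F_0)\to0$, because $F_0$ is fixed and has finite variance. Centering a law cannot increase its $d_2$ distance from the centered law $F_0$. Hence $\E\,d_2^2(\hat F,F_0)\to0$ uniformly.

Now couple $F_0$ and $\hat F$ optimally and independently in each of the $n$ coordinates. The differences are independent and centered, so, as in~\cite{bf81,lopes},
\[
\mathcal E_\rho^2\big(\Phi_\rho(\hat F;c);c\big)\le d_2^2(\hat F,F_0)/\sigma^2
\]
for all $\rho$ and $c$. \qed

\paragraph{Theorem~\ref{thm:main}(ii).} There is a $\delta>0$ such that $r_n\ge n(\log n)^\delta$ along a subsequence. Work along this subsequence, with the models of Appendix~\ref{app:lower}. Up to a constant factor, $X$ is a standard Gaussian $n\times p$ matrix plus a matrix of Frobenius norm $O_{\P}(\sqrt n)$. Since $p/n\to\infty$, Lemma~\ref{lem:standard}(c) shows that the condition number of $XX\T$ tends to $1$ in probability.

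Let $e_1$ be the first coordinate vector of $\R^n$. Then $a:=a_\rho(X_1)=XX\T(XX\T+\rho I)^{-1}e_1$. The positive definite matrix in this formula has condition number no larger than that of $XX\T$. Hence, uniformly in $\rho\ge0$,
\[
d_2\Big(\frac{\Phi_\rho(F_0;X_1)}{\sqrt{v_\rho(X_1)}},\ \frac{F_0}\sigma\Big)\le\Big\|\frac a{\|a\|_2}-e_1\Big\|_2\to0
\]
in probability, where dividing a law by a number means rescaling the variable.

The variance $\sigma^2$ is the same for $F_+$ and $F_-$, so $v_\rho(X_1)$ is the same function of the data under both. Put $\kappa=d_2(F_+,F_-)/3$, and recall that $\sigma\le1$. Consider the test that selects whichever of $F_\pm/\sigma$ is nearer to $\hat G/\sqrt{v_\rho(X_1)}$. Outside an event of probability $o(1)$, it is correct whenever $\mathcal E_\rho(\hat G;X_1)<\kappa$. By Theorem~\ref{thm:lower}, its error probabilities under $\Q_+$ and $\Q_-$ add up to at least $1-o(1)$. Since $\Q_\pm$ are mixtures over $\cP(r_n;F_\pm)$, the first claim follows. For the second, use the test that selects whichever of $F_\pm$ is nearer to $\hat G$. \qed

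\paragraph{Corollary~\ref{cor:ci}.} For every $\delta>0$, we have $r_n\le n'(\log n')^\delta$ for all large $n$. So the last paragraph of Appendix~\ref{app:upper} provides $L_n\to\infty$ for the sample size $n'$. With probability tending to $1$, we have $\int\hat g^2dP\le\log n'$. Conditioning on $\hat g$ and using Markov's inequality, we find that $d_1(\hat H_{\hat g},H_{\hat g})\le h_n^2$ with probability tending to $1$.

If $d_1(F,G)\le h^2$, then monotonicity gives $F(t)\le G(t+h)+h$ for all $t$, and likewise with $F$ and $G$ exchanged. Therefore $G([s-h,t+h])\ge F([s,t])-2h$ for all $s\le t$. Taking $(F,G)=(\hat H_{\hat g},H_{\hat g})$ gives the coverage bound. Exchanging the two laws shows that any $[s_1,s_2]$ with $H_{\hat g}$-mass at least $1-\alpha$ satisfies $t_2-t_1\le s_2-s_1+2h_n$, which gives the length bound. \qed

\section{Background results}

The first lemma is a special case of the Rosenthal--Burkholder inequality in Hilbert space~\cite[Theorem 4.1]{pinelis}.

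\begin{lemma}\label{lem:rosenthal}
Let $V_1,\dots,V_m$ be i.i.d.\ random vectors with $\E\|V_1\|_2^2\le a^2$ and $\|V_1\|_2\le b$ almost surely. For each $s\ge2$, there is a constant $C_s$, not depending on the dimension, such that
\[
\Big(\E\Big\|\frac1m\sum_{i=1}^m(V_i-\E V_i)\Big\|_2^s\Big)^{1/s}\le C_s\Big(\frac a{\sqrt m}+\frac bm\Big).
\]
\end{lemma}

\begin{lemma}\label{lem:standard}
(a) Let $Z$ be a square-integrable function of independent variables, and let $Z^{(i)}$ be any function of all of them but the $i$th. Then $\var Z\le\sum_i\E(Z-Z^{(i)})^2$.

\noindent(b) If $Z$ is a Rademacher sum whose squared coefficients add up to at most $s^2$, then $\E\exp(Z^2/(4s^2))\le\sqrt2$.

\noindent(c) If $n\le p$ and $u>0$, then with probability at least $1-2e^{-u^2/2}$, all $n$ singular values of a standard Gaussian $n\times p$ matrix lie within $\sqrt n+u$ of $\sqrt p$.
\end{lemma}

Part (a) is the Efron--Stein inequality~\cite[Theorem 3.1]{blm}, and part (c) is~\cite[Theorem II.13]{ds}. For part (b), let $G$ be an independent standard Gaussian variable. Then $\E e^{Z^2/(4s^2)}=\E e^{GZ/(\sqrt2s)}\le\E e^{G^2/4}=\sqrt2$.

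\end{document}
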